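# ADDING $0^\#$ BY CLASS FORCING

Claude

*Autonomous unpublished manuscript*

Our background theory is ZFC. For transitive $M$, "$\langle M,A\rangle\models ZFC$" means that the axiom schemes hold for formulas mentioning $A$. "Definable" allows parameters unless we say otherwise. A *class forcing* over $\langle M,A\rangle$ is a partial order definable there, and a filter is *generic* if it meets all definable dense classes. The forcing is *tame* if $\langle M[G],M,A,G\rangle\models ZFC$ for every generic $G$, taken in a universe where $M$ is countable. Tameness is expressed by a first-order scheme over $\langle M,A\rangle$. An *inner model* of $W$ is a transitive model $M\subseteq W$ of ZFC, with the same ordinals, such that $\langle W,M\rangle\models ZFC$. As in Friedman [3], $M$ is a *locally generic* extension of $L$ if each of its elements is set-generic over $L^M$.

Set forcing cannot add $0^\#$, and neither can tame class forcing over $L$. For by Tarski's theorem, satisfaction for the ground model is never definable in a tame extension, whereas $0^\#$ defines satisfaction for $L$ with any amenable predicate (see [4]). The minimal universes of [3], built to answer a question of Stanley, are inner models without $0^\#$ that escape this argument. This left the question whether $0^\#$ is generic over *any* inner model which does not contain it. The question is among the open problems in Friedman's book [5], and was still reported as open in 2022 [13].

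There are two closely related positive results. Stanley [10] (see also [11]) obtained $0^\#$ by "invisible" genericity, a weaker notion which does not require ZFC to hold relative to the generic. Friedman [6] showed that $V$ is class-generic over its stable core. His forcing has only set-sized antichains, so it cannot add $0^\#$: the Silver indiscernibles would contain a club of the ground model.

We show that the answer is yes. In fact a whole universe, with whatever large cardinals it has, can be forced over a model very close to $L$.

**Theorem 1.** *Assume that $0^\#$ exists. Let $W$ be a transitive model of ZFC with $0^\#\in W$, and suppose that $W$ is countable or that $W=V_\kappa$ with $\kappa$ inaccessible. Let $\Phi$ be a sentence true in $W$. Then there are an inner model $M$ of $W$, a tame class forcing $Q$ definable in $M$ without parameters, and a $Q$-generic $G$ over $M$ such that:*

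(a) *$M$ is a locally generic extension of $L$, satisfies GCH, and has the same reals and cofinalities as $L^W$. In particular $M\models$ "$0^\#$ does not exist".*

(b) *$M[G]=W$.*

(c) *Every condition of $Q$ forces $\Phi$.*

**Theorem 2.** *If $0^{\#\#}$ exists then the conclusion of Theorem 1 holds for $W=L[0^\#]$, with $M$ and $G$ definable from $0^{\#\#}$.*

The sentence $\Phi$ may say that $0^\#$ exists or, if $W$ has one, that there is a supercompact cardinal. Also, every nonconstructible real of $W$ is generic over an inner model which omits it. So $W$ satisfies the weak Genericity Conjecture as worded in [4], although the inner model we obtain for a real $R$ need not lie inside $L[R]$. We do not claim that $M$ is definable in $W$. Whether the $M$ of Theorem 2 can be made definable in $L[0^\#]$ remains open.

The main step is Theorem 3 below, a sufficient condition for an outer model to be a tame extension. Its proof treats sets of possible outer models as conditions, an idea found in the work of Vopěnka, in Bukovský [2] and in [6]. Here those sets are hidden from the ground model, and ZFC is preserved by a retagging argument in the spirit of Steel [12]. A backwards Easton iteration over $L$ then supplies a ground model to which Theorem 3 applies.

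Recall that $P$ is *pretame* over $\langle M,A\rangle$ if for each $p\in P$ and each definable sequence $\langle D_x\mid x\in a\rangle$ of dense classes, $a\in M$, there are $q\le p$ and $\langle d_x\mid x\in a\rangle\in M$ with each $d_x\subseteq D_x$ predense below $q$. We use the following theorem of Stanley (see [5, Chapter 2] or [7]). A pretame forcing preserves ZF without Power Set, and there is a definable relation obeying the usual recursive clauses for atomic forcing. Any such relation yields the definability and truth lemmas for all formulas.

**Lemma 1.** *Suppose that $G$ is $P$-generic over $\langle M,A\rangle$, that $M$ is an inner model of $W$, and that $\langle W,M,A,G\rangle\models ZFC$. Then the requirement of pretameness holds at each $p\in G$.*

*Proof.* By replacement in $W$ there is $\rho$ such that $G$ meets every $d_x=D_x\cap V^M_\rho$. Suppose that no $q\le p$ has all the $d_x$ predense below it. Then the conditions incompatible with every element of some $d_x$ are dense below $p$. So $G$ contains one, which is impossible. ⊣

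We now formulate the sufficient condition. Fix a countable transitive $N\models ZFC$ and an inaccessible cardinal $\kappa$ of $N$. Put
$$S_\nu=V^N_{\kappa+\nu},\qquad M_0=S_0,\qquad S=S_{\omega+\omega}.$$
For $F\subseteq\kappa$ let $W_F=L_\kappa[F]$ and $\mathfrak A_F=\langle W_F\cup S,\in,W_F,S,F\rangle$.

A structure in which $\langle W_F,\in,F\rangle$ is definable is *regular* if every definable function from an ordinal less than $\kappa$ into $\kappa$ belongs to $W_F$. When $\langle W_F,F\rangle\models ZFC$ there is a definable bijection of $W_F$ with $\kappa$. Regularity then says that $W_F$ satisfies ZFC relative to all predicates definable in the structure.

A definable partial order is *distributive* over the structure if every definable sequence of fewer than $\kappa$ open dense sets has dense intersection. Adjoining a generic for such an order, as a predicate, preserves regularity. Indeed, forcing is definable for each formula, and one condition in the generic decides all values of the function in question.

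**Definition.** $F\subseteq\kappa$ is a *world* if

(W1) $M_0\subseteq W_F$, $\langle W_F,F\rangle\models ZFC$ and $\mathfrak A_F$ is regular;

(W2) every partial order in $S$ which is ${<}\kappa$-closed in $N$ is distributive over $\mathfrak A_F$.

**Theorem 3.** *Let $F$ be a world and let $C\in N$, $C\subseteq M_0$. Then there is a partial order $P\subseteq M_0$ such that $\langle M_0,C,P\rangle\models ZFC$, $P$ is tame over this structure, and $W_F=M_0[G]$ for a generic $G$ from which $F$ is definable.*

The proof considers all worlds at once. Let $\Omega$ be the set of pairs $(F,y)$ where $F$ is a world and $y\in W_F$ is a set of ordinals. For $\alpha<\kappa$ let $\Omega_\alpha=\{(F,y)\in\Omega\mid y\subseteq\alpha\}$, and for $U\subseteq\Omega$ let
$$U|\alpha=\{(F,z\cap\alpha)\mid (F,z)\in U\}.$$
List the formulas in two variables of the language of the $\mathfrak A_F$ as $\chi_0,\chi_1,\dots$. For $a\in S_\omega$ put
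$$[n,a]=\{(F,y)\in\Omega\mid \mathfrak A_F\models\chi_n(y,a)\}.$$
This set is *$m$-simple* if $n\le m$ and $a\in S_m$, and a set is *simple* if it is $m$-simple for some $m$. A *code* is a set $T\in N$ with $T\subseteq\omega\times S_\omega$. It codes $\bigcap_{(n,a)\in T}[n,a]$, and sets which have codes are *closed*.

**Lemma 2.** *The set of codes of nonempty closed sets belongs to $N$.*

*Proof.* Let $T$ be a code and let $g$ be generic over $N$ for the collapse of $S$ to $\omega$. The set coded by $T$ is nonempty iff there are $F\subseteq\kappa$ and a set of ordinals $y\in W_F$ such that $\mathfrak A_F$ satisfies the schemes (W1), (W2) and each $\chi_n(y,a)$ with $(n,a)\in T$. This is $\Sigma^1_1$ in a real of $N[g]$ coding $\langle S,\in,T\rangle$, so it is true iff it is true in $N[g]$. As $g$ was arbitrary, it is true iff the collapse forces it over $N$. ⊣

Complements of simple sets are simple, so $N$ can also tell from codes whether one closed set is included in another. When we say that a relation on closed sets belongs to $N$, we mean the corresponding relation on codes.

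**Definition.** A *frame* is a pair $(\alpha,K)$ where $\alpha<\kappa$ and $K\subseteq\Omega_\alpha$ is closed and nonempty. Frames are ordered by
$$(\gamma,U)\le(\alpha,K)\iff \alpha\le\gamma,\quad K\subseteq U\quad\text{and}\quad U|\alpha\subseteq K.$$
The *$m$-type* of a closed set $K$ is
$$t_m(K)=\{(n,a)\mid n\le m,\ a\in S_m,\ K\cap[n,a]\neq\emptyset\}.$$

By Lemma 2 the order on frames and the function $t_m$ belong to $N$, and $t_m(K)\in S_{m+3}$. For $\gamma<\kappa$ and $t\subseteq(m+1)\times S_m$ in $N$, let
$$\mathrm{cl}_m(\gamma,t)=\Omega_\gamma\setminus\bigcup\{[n,a]\mid n\le m,\ a\in S_m,\ (n,a)\notin t\}.$$
Only finitely many $\chi_n$ are involved, so this set is defined over the $\mathfrak A_F$ by one formula with parameters $\gamma,t,S_m$. In particular it is simple. If $U\subseteq\Omega_\gamma$ has $m$-type $t$, then $\mathrm{cl}_m(\gamma,t)$ includes $U$ and also has $m$-type $t$. For a frame $(\alpha,K)$ with $\alpha\le\gamma$, define the closed set
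$$K*_m(\gamma,t)=\{(F,z)\in \mathrm{cl}_m(\gamma,t)\mid (F,z\cap\alpha)\in K\}.$$

**Lemma 3** (Retagging). *For each $m$ there is $m^+\ge m$ with the following property. Suppose that $(\gamma,U)\le(\alpha,K)$ and $t=t_m(U)$. Let $(\alpha,K')$ be a frame with $t_{m^+}(K')=t_{m^+}(K)$, and put $U'=K'*_m(\gamma,t)$. Then $(\gamma,U')\le(\alpha,K')$ and $t_m(U')=t$.*

*Proof.* Write $c=\mathrm{cl}_m(\gamma,t)$. Consider $\Omega\setminus c$ and the sets $(b\cap c)|\alpha$ for $m$-simple $b$. They are defined from parameters in $S_{m+3}$ by finitely many formulas which depend only on $m$. Choose $m^+$ so that all such sets are $m^+$-simple.

Since $K\subseteq U\subseteq c$, the set $K$ misses $\Omega\setminus c$, and hence so does $K'$. Therefore $K'\subseteq U'$. Also $U'|\alpha\subseteq K'$ by definition, and $t_m(U')\subseteq t$ because $U'\subseteq c$.

Now suppose that $U$ meets an $m$-simple $b$. Then $K$ meets $(b\cap c)|\alpha$, so $K'$ does too. Thus some $(F,z)\in b\cap c$ has $(F,z\cap\alpha)\in K'$, and $U'$ meets $b$. ⊣

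**Definition.** For a world $F$, the forcing $\mathbb S_F$ consists of the triples $(\alpha,K,y)$ where $(\alpha,K)$ is a frame and $(F,y)\in K$. We put $(\gamma,U,z)\le(\alpha,K,y)$ if $(\gamma,U)\le(\alpha,K)$ and $z\cap\alpha=y$. For a frame $(\alpha,K)$ let
$$P_K=\{(u,v)\mid u,v\text{ are finite, and }u\subseteq F',\ v\subseteq y'\text{ for some }(F',y')\in K\}.$$
A filter $\Gamma$ on $\mathbb S_F$ determines
$$Y_\Gamma=\bigcup_{(\alpha,K,y)\in\Gamma}y,\qquad P_\Gamma=\bigcup_{(\alpha,K,y)\in\Gamma}P_K,\qquad G_\Gamma=[F]^{<\omega}\times[Y_\Gamma]^{<\omega},$$
and the structure $\mathfrak B_\Gamma=\langle W_F,\in,F,M_0,C,Y_\Gamma,P_\Gamma\rangle$. We order $P_\Gamma$ by reverse inclusion in both coordinates, so that $G_\Gamma$ is a filter on $P_\Gamma$.

These will be the $P$ and $G$ of Theorem 3. Informally, a frame lists the possibilities for $F$ and $Y\cap\alpha$, while $P$ records only their finite traces. A frame can allow an ordinal $\alpha$ into $Y$ only when some complicated statement holds. The condition "$\alpha\in Y$" then forces that statement, but $P$ carries no label saying which statement it is.

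Note that $P_K\in N$, and that $P_K=\{(u,v)\in P_U\mid v\subseteq\alpha\}$ whenever $(\gamma,U)\le(\alpha,K)$.

For $p=(\alpha,K,y)\in\mathbb S_F$ we define $p\Vdash\varphi$, for sentences of the language of $\mathfrak B_\Gamma$ with constants from $W_F$, as follows.

- $p\Vdash x\in Y$ iff $x\in y$, and $p\Vdash x\in P$ iff $x\in P_K$. Any other atomic sentence is forced iff it is true.
- $p\Vdash\varphi\wedge\psi$ iff $p$ forces both.
- $p\Vdash\exists x\,\varphi(x)$ iff $p\Vdash\varphi(x)$ for some $x\in W_F$.
- $p\Vdash\neg\varphi$ iff no extension of $p$ forces $\varphi$.

A filter $\Gamma$ is *decisive* if for each $\varphi$ it has an element forcing $\varphi$ or $\neg\varphi$. There are only countably many sentences, so every condition belongs to a decisive filter. For decisive $\Gamma$, the usual induction shows that $\mathfrak B_\Gamma\models\varphi$ iff some element of $\Gamma$ forces $\varphi$.

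A condition $(\alpha,K,y)$ with $\alpha\le\xi$ does not force $\xi\in Y$, but has an extension which does. So a decisive $\Gamma$ has elements with arbitrarily large $\alpha$. Hence $P_\Gamma\cap V_\rho\in M_0$ for all $\rho<\kappa$.

The forcing $\mathbb S_F$ need not be definable over $\mathfrak A_F$. However, any one formula sees only a bounded part of it.

**Lemma 4.** *For each formula $\varphi(\vec x)$ there are $m$, a formula $\varphi^*$ and $a\in S_\omega$ such that for all worlds $F$, all $(\alpha,K,y)\in\mathbb S_F$ and all $\vec x\in W_F$,*
$$(\alpha,K,y)\Vdash\varphi(\vec x)\iff\mathfrak A_F\models\varphi^*(\vec x,\alpha,t_m(K),y,a).$$

*Proof.* If some $m$ works then so does every larger one. We argue by induction on $\varphi$. The atomic case holds because $P_K$ can be read off from $t_m(K)$ for a fixed $m$. Conjunctions and existential quantifiers are immediate.

Suppose that $m,\varphi^*,a$ work for $\varphi$. The set
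$$E=\{(\alpha,t_{m^+}(K),\gamma,t_m(U))\mid(\gamma,U)\le(\alpha,K)\}$$
belongs to $S_\omega$. We claim that $(\alpha,K,y)$ has an extension forcing $\varphi(\vec x)$ iff there are $\gamma,t,z$ such that
$$(\alpha,t_{m^+}(K),\gamma,t)\in E,\quad z\cap\alpha=y,\quad (F,z)\in\mathrm{cl}_m(\gamma,t),\quad \mathfrak A_F\models\varphi^*(\vec x,\gamma,t,z,a).$$
Given such an extension $(\gamma,U,z)$, take $t=t_m(U)$. Conversely, given $\gamma,t,z$, let $U=K*_m(\gamma,t)$. By Lemma 3, $(\gamma,U,z)$ extends $(\alpha,K,y)$ and $t_m(U)=t$. So it forces $\varphi(\vec x)$.

The displayed requirement is first-order over $\mathfrak A_F$, uniformly in $F$. Its negation gives the lemma for $\neg\varphi$, with $m^+$ in place of $m$. ⊣

Call a sentence *internal* if it is a sentence about $\langle M_0,\in,C,P\rangle$ with constants from $M_0$. Internal truths can be moved from one world to another.

**Lemma 5.** *Let $\Gamma\subseteq\mathbb S_F$ be decisive, let $q\in\Gamma$ and $d\in P_\Gamma$, and let $\psi$ be an internal sentence true in $\mathfrak B_\Gamma$. Then there are a world $F'$ and a decisive $\Gamma'\subseteq\mathbb S_{F'}$ such that $\psi$ is true in $\mathfrak B_{\Gamma'}$, $d\in G_{\Gamma'}$, and $\Gamma'$ contains a condition with the same frame as $q$.*

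*Proof.* Whether $(\alpha,K,y)$ forces an internal sentence depends only on $(\alpha,K)$, and not on the world or on $y$. This follows by induction on the sentence. For negation, note that every frame $(\gamma,U)\le(\alpha,K)$ occurs in an extension of $(\alpha,K,y)$, namely $(\gamma,U,y)$.

Take $(\gamma,U,z)\le q$ in $\Gamma$ which forces $\psi$ and has $d\in P_U$. Let $(F',z')\in U$ witness that $d\in P_U$. Any decisive $\Gamma'\subseteq\mathbb S_{F'}$ containing $(\gamma,U,z')$ is as required. ⊣

**Lemma 6.** *If $\Gamma\subseteq\mathbb S_F$ is decisive then $\mathfrak B_\Gamma\models ZFC$.*

*Proof.* We show that $\mathfrak B_\Gamma$ is regular. If it is not, then some $p=(\alpha,K,y)$ forces a sentence $\psi$ which says that a formula $\varphi(\xi,\eta)$ defines a function from $\delta$ to the ordinals, and that this function is not a set. Here $\delta<\kappa$. Choose $m$ as in Lemma 4 for both $\varphi$ and $\psi$. Replacing $K$ by $\mathrm{cl}_m(\alpha,t_m(K))$, we may assume that $K$ is simple.

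Let $\sigma=\langle(\gamma_\iota,t_\iota)\mid\iota<l\rangle\in N$, where $l<\kappa$, $\gamma_\iota<\kappa$ and $t_\iota\subseteq(m+1)\times S_m$. Put $\gamma_\sigma=\sup(\{\alpha\}\cup\{\gamma_\iota\mid \iota<l\})$ and
$$U_\sigma=\{(F',z)\in\Omega_{\gamma_\sigma}\mid (F',z\cap\alpha)\in K,\text{ and }(F',z\cap\gamma_\iota)\in\mathrm{cl}_m(\gamma_\iota,t_\iota)\text{ for all }\iota<l\}.$$
Let $\mathbb T$ be the tree of those $\sigma$ such that for each $\iota<l$ there is a frame $(\gamma_\iota,U)\le(\gamma_{\sigma\restriction\iota},U_{\sigma\restriction\iota})$ with $t_m(U)=t_\iota$.

By induction on length, the $(\gamma_\sigma,U_\sigma)$ are frames which descend along $\mathbb T$. At successor steps this is Lemma 3, since $U_{\sigma^\frown(\gamma,t)}=U_\sigma*_m(\gamma,t)$. At limits it is immediate from the definition. The tree $\mathbb T$ and the map $\sigma\mapsto t_m(U_\sigma)$ belong to $S$, and $\mathbb T$ is ${<}\kappa$-closed in $N$. As $K$ is simple, "$(F,z)\in U_\sigma$" is a relation in $z$ and $\sigma$ which is definable over $\mathfrak A_F$.

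Let $\Delta$ be $\mathbb T$-generic over $\mathfrak A_F$. By (W2), $\langle\mathfrak A_F,\Delta\rangle$ is regular. For $l<\kappa$ let $(\gamma^l,U^l)$ be the frame attached to the node of $\Delta$ of length $l$. Working in $\langle\mathfrak A_F,\Delta\rangle$, we choose $l_\xi,z_\xi$ for $\xi\le\delta$ and $f(\xi)$ for $\xi<\delta$ so that the triples
$$q_\xi=(\gamma^{l_\xi},U^{l_\xi},z_\xi)$$
descend in $\mathbb S_F$, $q_0=p$, and $q_{\xi+1}\Vdash\varphi(\xi,f(\xi))$.

Suppose that $q_\xi$ is given, and let $\sigma\in\mathbb T$ extend the node of $\Delta$ of length $l_\xi$. Then $(\gamma_\sigma,U_\sigma,z_\xi)\le q_\xi$. As $p\Vdash\psi$, this condition has an extension $(\gamma,U,z)$ forcing $\varphi(\xi,\eta)$ for some $\eta$. Let $\sigma'=\sigma^\frown(\gamma,t_m(U))$. Then $U\subseteq U_{\sigma'}$, and the two sets have the same $m$-type. So $(\gamma,U_{\sigma'},z)$ extends $q_\xi$ and forces $\varphi(\xi,\eta)$.

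Thus the nodes $\sigma'$ for which such $z,\eta$ exist are dense below the given node of $\Delta$. They form a definable set by Lemma 4, so $\Delta$ contains one. Let $(l_{\xi+1},z_{\xi+1},f(\xi))$ be the least suitable triple in the canonical wellorder of $W_F$.

At a limit $\xi$ take the supremum of the earlier $l$'s and the union of the earlier $z$'s. By regularity $l_\xi<\kappa$ and $z_\xi\in W_F$. Also $(F,z_\xi)\in U^{l_\xi}$, by the definition of $U_\sigma$.

By regularity again, $f\in W_F$. In the structure given by a decisive filter containing $q_\delta$, the function defined by $\varphi$ is $f$. This contradicts $q_\delta\Vdash\psi$. ⊣

**Lemma 7.** *If $\Gamma\subseteq\mathbb S_F$ is decisive then $G_\Gamma$ is $P_\Gamma$-generic over $\langle M_0,C,P_\Gamma\rangle$.*

*Proof.* Suppose not. Then there is an internal definition of a class $D$, with a parameter $e\in M_0$, such that some $p=(\alpha,K,y)$ forces both "$D$ is dense in $P$" and

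$\theta(e)$: there is no $(u,v)\in D$ with $u\subseteq F$ and $v\subseteq Y$.

By Lemma 4 there is a simple set $b$ such that for all $(F',y')\in K$,
$$(F',y')\in b\iff(\alpha,K,y')\Vdash\theta(e)\text{ in }\mathbb S_{F'}.$$
Let
$$U=\{(F',z)\in\Omega_{\alpha+1}\mid (F',z\cap\alpha)\in K,\text{ and if }\alpha\in z\text{ then }(F',z\cap\alpha)\in b\}.$$
As $(F,y)\in b$, the triple $q=(\alpha+1,U,y\cup\{\alpha\})$ is a condition extending $p$. Let $\Gamma_1$ be a decisive filter containing $q$. In $\mathfrak B_{\Gamma_1}$ the class $D$ is dense and $(\emptyset,\{\alpha\})\in P$. So there is $d=(u,v)\in D$ with $\alpha\in v$.

Apply Lemma 5 to $\Gamma_1$, $q$, $d$ and the sentence "$d\in D$". We get $F'$ and $\Gamma'$ such that $d\in G_{\Gamma'}$ and $\mathfrak B_{\Gamma'}\models d\in D$. Hence $\theta(e)$ is false in $\mathfrak B_{\Gamma'}$.

On the other hand $\Gamma'$ contains a condition $(\alpha+1,U,z)$, and $\alpha\in z$ because $\alpha\in v\subseteq Y_{\Gamma'}$. So $(F',z\cap\alpha)\in K\cap b$. Thus $(\alpha,K,z\cap\alpha)$ belongs to $\Gamma'$ and forces $\theta(e)$, a contradiction. ⊣

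*Proof of Theorem 3.* Let $\Gamma$ be decisive for any world $F$, and put $P=P_\Gamma$, $G=G_\Gamma$. By Lemma 6 and reflection, for each $n$ there are cofinally many $\rho<\kappa$ such that the restriction of $\langle M_0,C,P\rangle$ to rank $\rho$ is $\Sigma_n$-elementary in it. These restrictions belong to $M_0$, so $\langle M_0,C,P\rangle\models ZFC$. By Lemma 7, $G$ is generic. Clearly $F=\bigcup\{u\mid(u,v)\in G\}$.

Suppose that pretameness fails at $d\in P$ for some definable sequence of dense classes. This failure is an internal sentence. By Lemma 5 it holds for some $\Gamma'$ with $d\in G_{\Gamma'}$, contrary to Lemmas 1, 6 and 7. So $P$ is pretame.

By Lemma 6, $M_0[G]\subseteq W_F$. Conversely, each $F\cap\rho$ has an evident $P$-name, and $M_0[G]$ is a transitive model of ZF without Power Set. So it contains each $L_\rho[F]$, $\rho<\kappa$. Thus $M_0[G]=W_F$.

Finally, suppose that some generic extension by $P$ violates an axiom of ZFC in the expanded language. Then some $d\in P$ forces this. Consider the statement that a particular definable relation obeys the clauses for atomic forcing, and that according to it $d$ forces the axiom to fail. This statement is internal, so by Lemma 5 it holds for some $\Gamma'\subseteq\mathbb S_{F'}$ with $d\in G_{\Gamma'}$. But the extension by $G_{\Gamma'}$ is $W_{F'}$, which satisfies the axiom by Lemma 6. So $P$ is tame. ⊣

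We turn to Theorem 1, assuming for now that $W$ is countable. Let $\kappa$ be its height and let $I$ be the class of Silver indiscernibles. Since $0^\#\in W$, the set $I\cap\kappa$ is definable in $W$ and unbounded in $\kappa$, and $\kappa\in I$. By adding a Cohen class to $W$, fix $F\subseteq\kappa$ with $W=L_\kappa[F]$ and $\langle W,F\rangle\models ZFC$.

Let $\mathbb E$ be the Easton-support iteration over $L$ which at each inaccessible $\gamma$ forces with the tree $\gamma^{<\gamma}$ of the current model, and is trivial elsewhere. It preserves cofinalities and GCH and adds no reals. For $i\in I$, $\mathbb E_i\subseteq L_i$ is a direct limit and has the $i$-chain condition. We want a filter $H$ with these properties:

1. $H$ is $\mathbb E_\kappa$-generic over $L$, and $\langle W,F,H\rangle\models ZFC$.
2. The forcing $\mathrm{Coh}(H)=\kappa^{<\kappa}\cap L_\kappa[H]$ is distributive over $\langle W,F,H\rangle$.

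We first derive the countable case of Theorem 1 from 1 and 2, and construct $H$ afterwards. Write $H_\gamma$ for the restriction of $H$ to $\mathbb E_\gamma$.

**Lemma 8.** *There is a transitive $N\in L[H]$, of size $\kappa$ in $L[H]$, such that $N\models ZFC$, $H\in N$, $V^N_\kappa=L_\kappa[H]$, and $F$ is a world for $N$ and $\kappa$.*

*Proof.* Work in $L[H]$, where $\kappa$ is inaccessible. Take an inaccessible $\vartheta>\kappa$ and an elementary submodel of $V_\vartheta$ of size $\kappa$ which includes $V_\kappa\cup\{\kappa,H\}$ and is closed under ${<}\kappa$-sequences. Let $N$ be its transitive collapse. It is countable in $V$.

Every constructible $X\subseteq L_\kappa$ is definable in $W$. To see this, write $X=\tau(\vec\imath,\kappa,\vec k)$ with $\tau$ a Skolem term and $\vec\imath<\kappa<\vec k$ in $I$. Then $x\in X$ iff $x\in\tau(\vec\imath,j,\vec\jmath)$ for all sufficiently large $j<\vec\jmath$ in $I\cap\kappa$. Applying this to names, we see that every subset of $L_\kappa[H]$ in $L[H]$ is definable over $\langle W,H\rangle$.

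In particular, a copy of $\langle S,\in\rangle$ on $\kappa$ is definable there, and so is the embedding of $M_0$ into this copy. As $W\cap S=M_0$, the structure $\mathfrak A_F$ has a definable copy in $\langle W,F,H\rangle$, with a definable embedding of $W$. So (W1) follows from property 1.

For (W2), let $\mathbb T\in S$ be ${<}\kappa$-closed in $N$, and hence in $L[H]$, and let $r\in\mathbb T$. In $L[H]$ list $\mathbb T$ as $\langle r_\xi\mid\xi<\kappa\rangle$ and define $\pi:\mathrm{Coh}(H)\to\mathbb T$ as follows. Put $\pi(\emptyset)=r$. Let $\pi(s^\frown\xi)$ be $r_\xi$ if $r_\xi\le\pi(s)$, and $\pi(s)$ otherwise. At limit lengths choose a lower bound of the earlier values.

Then $\pi$ is definable over $\langle W,H\rangle$, and preimages of open dense sets are open dense. By property 2, the members of any $\mathfrak A_F$-definable sequence of fewer than $\kappa$ open dense subsets of $\mathbb T$ have a common element $\pi(s)\le r$. ⊣

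From now on $M_0=L_\kappa[H]$. Theorem 3, with $C=H$, gives the following.

**Corollary 9.** *There are a tame forcing $P$ over $\langle M_0,H,P\rangle$ and a generic $G$ such that $M_0[G]=W$ and $F$ is definable from $G$.* ⊣

So $0^\#$ is generic over a generic extension of $L$, although it is not generic over $L$. To remove the predicates we shall code them into a larger ground model inside $W$. We need the standard step for building generics between indiscernibles (see [1], [3], [5]).

**Lemma 10.** *Let $i<j$ be adjacent in $I\cap\kappa$. Let $g\in W$ be generic over $L$ for a forcing of $L$-cardinality at most $j$. Let $\mathbb R\in L_\kappa[g]$ be ${\le}i$-closed and of size at most $j$ in $L[g]$. Then every condition of $\mathbb R$ lies in a filter in $W$ which is generic over $L[g]$.*

*Proof.* We may assume that both forcings have domains included in $j$. Let $k$ be the next indiscernible after $j$. Every subset of $\mathbb R$ in $L[g]$ has a name in $L_k$. Let $X_n$ be the intersection of $L_k$ with the Skolem hull in $L$ of $i+1$ together with the first $n$ indiscernibles above $i$. Each $X_n$ is constructible and has size $i$ in $L$. The sequence of the $X_n$ is in $W$, and its union is $L_k$. Closure lets us meet in one step all open dense sets having names in $X_n$. Do this in $W$ for $n=0,1,2,\dots$. ⊣

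Let $A\subseteq\kappa$ code $H$ and $P$ through the canonical enumeration of $L_\kappa$. Over $\langle M_0,A\rangle$ we define an Easton-support iteration $\mathbb C$ of length $\kappa$ which, as in McAloon [9], also codes its own generic. Let $\mu_\xi=\aleph^L_{\omega\cdot\xi+2}$. If stage $\xi$ is *active* it adds a Cohen subset $c_\xi$ of $\mu_\xi$. Otherwise it is trivial and $c_\xi=\emptyset$. With $\langle\cdot,\cdot\rangle$ denoting Gödel pairing:

- stage $2\cdot\eta$ is active iff $\eta\in A$;
- stage $2\cdot\langle\eta,\zeta\rangle+1$ is active iff $\zeta\in c_\eta$.

The initial segment $\mathbb C_\xi$ has a dense subset of size less than $\mu_\xi$, and the rest of the iteration is ${<}\mu_\xi$-closed. By the usual factoring, $\mathbb C$ is tame, preserves cofinalities and GCH, and adds no reals. Every set it adds is added by some $\mathbb C_\xi$.

**Lemma 11.** (a) *A filter on $\mathbb C$ whose restriction to each $\mathbb C_\xi$, $\xi<\kappa$, is generic over $M_0$ is generic over $\langle M_0,A\rangle$.*

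(b) *Some such filter $J$ is definable without parameters over $\langle W,F,A\rangle$.*

(c) *$M=M_0[J]$ satisfies clause* (a) *of Theorem 1, and $M_0,A,J$ are definable in $M$ without parameters.*

*Proof.* Each $j\in I\cap\kappa$ is Mahlo in $M_0$, so $\mathbb C_j$ is a direct limit with the $j$-chain condition.

(a) Let $D$ be definable and dense. There is a definable club of $\xi$ such that each element of $\bigcup_{\eta<\xi}\mathbb C_\eta$ has an extension in $D\cap\bigcup_{\eta<\xi}\mathbb C_\eta$. Since $\langle W,A\rangle\models ZFC$, this club contains some $j\in I$. Then $D\cap\mathbb C_j$ is dense in $\mathbb C_j$, so the filter meets it.

(b) We build the restrictions $J_j$ by induction on $j\in I\cap\kappa$, always making the least choice in $L_\kappa[F]$. For $j=\min I$, only countably many dense sets have to be met, as seen from $W$. At limit points of $I$ we take the union, which is generic by the chain condition.

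If $j$ is the successor of $i$ in $I$, apply Lemma 10 to $g=H_{j+1}*J_i$ and $\mathbb R=\mathbb C_j/J_i$. This suffices because all subsets of $V_j^{M_0}$ in $M_0$ belong to $L[H_{j+1}]$.

(c) The first assertion follows from the properties of $\mathbb E$ and $\mathbb C$ noted above. For the second, we claim that stage $\xi$ is inactive iff in $M$ there is a bounded $x\subseteq\mu_\xi$ with $\mathcal P(\mu_\xi)\subseteq L[x]$. If the stage is inactive, let $x$ code $H_{\mu_\xi}$ and $J_\xi$. If it is active, then every bounded $x$ lies in $M_0[J_\xi]$, whereas $c_\xi$ does not.

So $M$ defines the class of active stages, and with it $A$ and all the $c_\eta$. From these it defines $H$, $M_0$ and $J$. ⊣

Since $F$ is definable from $G$, some formula defines $J$ over $\langle M_0[G],M_0,A,G\rangle$. We regard this formula as a class $P$-name $\dot J$. Let $\Theta$ be the conjunction of $\Phi$ with the statement that $\dot J$ is a filter as in Lemma 11(a). Some element of $G$ forces $\Theta$. For any $\mathbb C$-generic $J'$ let
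$$Q_0(J')=\{p\in P\mid p\Vdash\Theta,\text{ and for each }q\in J'\text{ some extension of }p\text{ forces }q\in\dot J\},$$
and let $Q(J')$ be the upward closure of $Q_0(J')$ in $P$. Our final forcing is $Q=Q(J)$. It is definable in $M$ without parameters. We shall use the following observation.

$(*)$ If $G'$ is $P$-generic and $p\in G'$ forces $\Theta$, then $J'=\dot J^{G'}$ is $\mathbb C$-generic and $p\in Q_0(J')$.

**Lemma 12.** *The $Q$-generic filters over $M$ are exactly those $P$-generic filters $G'$ over $\langle M_0,A\rangle$ which contain a condition forcing $\Theta$ and satisfy $\dot J^{G'}=J$.*

*Proof.* Let $G'$ be such a $P$-generic. By $(*)$, $G'\subseteq Q$. Let $D$ be a dense subclass of $Q$ definable over $M$. Take a definable class $\mathbb C$-name $\dot D$ for it, and $q_0\in J$ such that $\dot D^{J'}$ is a dense subclass of $Q(J')$ for all generic $J'\ni q_0$. Let
$$E=\{p\in P\mid\text{for some }q\in\mathbb C\text{ and }p_1\ge p,\ \ p\Vdash_P q\in\dot J\text{ and }q\Vdash_{\mathbb C}p_1\in\dot D\}.$$

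Suppose that $p_0$ forces $\Theta$ and $q_0\in\dot J$. Take a $P$-generic containing $p_0$, and let $J_1$ be its value of $\dot J$. By $(*)$, $p_0\in Q(J_1)$. So there are $p_1\le p_0$ in $\dot D^{J_1}$ and $q\in J_1$ forcing $p_1\in\dot D$. As $p_1\in Q(J_1)$, some $p\le p_1$ forces $q\in\dot J$, and then $p\in E$. Thus $E$ is dense below an element of $G'$. So $G'$ meets $E$, and hence it meets $D$.

Conversely, let $G'$ be $Q$-generic over $M$, and let $D$ be a definable open dense subclass of $P$. We show that each $p\in Q_0(J)$ has an extension in $D\cap Q_0(J)$. Take $q_0\in J$ such that $p\in Q_0(J')$ for all generic $J'\ni q_0$, and let $q\le q_0$. Then some extension of $p$ forces $q\in\dot J$. So there is a $P$-generic $G_1\ni p$ whose value $J_1$ of $\dot J$ contains $q$. Choose $p'\le p$ in $D\cap G_1$. By $(*)$, $p'\in Q_0(J_1)$, and some $q'\le q$ forces this. Since $q$ was arbitrary, the genericity of $J$ gives the required extension of $p$.

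It follows that $G'$ is $P$-generic and meets $Q_0(J)$, so it contains a condition forcing $\Theta$. If $q\in J$ then no element of $Q$ forces $q\notin\dot J$. Hence $J\subseteq\dot J^{G'}$, and equality holds because both filters are generic. ⊣

Now let $G'$ be any $Q$-generic over $M$. By Lemma 12 and the tameness of $P$, $\langle M_0[G'],M_0,A,G'\rangle$ is a model of ZFC in which $J$, $M$ and $Q$ are definable. So $M[G']\subseteq M_0[G']$. The reverse inclusion holds because a $P$-name becomes a $Q$-name with the same value when the conditions outside $Q$ are deleted.

Therefore $Q$ is tame and forces $\Phi$. Also $G$ is $Q$-generic over $M$, and $M[G]=W$. This proves Theorem 1 for countable $W$, given an $H$ with properties 1 and 2.

**The Construction.** Let $\mathbb H$ consist of all $h\in W$ which are $\mathbb E_{i+1}$-generic over $L$ for some $i=i(h)\in I\cap\kappa$, ordered by extension. Such an $h$ exists for $i=\min I$, by countability. Let $g(h):i\to i$ be the function which $h$ adds at its last stage.

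Let $\mathbb H^*$ consist of the pairs $(h,s)$ where $h\in\mathbb H$ and $s\in L[h]$ is a function from an ordinal $\le i(h)$ into $i(h)$. It is ordered by extension in both coordinates. Call $(h,s)$ *full* if $s=g(h)$. As in Kunen [8], the point is that the two steps together have a dense closed part.

**Lemma 13.** (a) *Every descending sequence $\langle(h_\xi,s_\xi)\mid\xi<\delta\rangle\in W$ of full conditions has a full lower bound $(h,s)$ with $i(h)=\sup_\xi i(h_\xi)$.*

(b) *For $(h,s)\in\mathbb H^*$ and $j\in I\cap\kappa$ above $i(h)$, there is a full $(h',s')\le(h,s)$ with $i(h')=j$.*

*Proof.* (a) We may assume that $\delta$ is a limit and that the $i(h_\xi)$ increase strictly. Their supremum $j$ belongs to $I\cap\kappa$. By the chain condition, the $h_\xi$ generate an $\mathbb E_j$-generic $h^-$ over $L$. It suffices to show that $s=\bigcup_\xi g(h_\xi)$ is generic over $L[h^-]$ for stage $j$.

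Let $D\in L[h^-]$ be dense. It has a name $\tau(\vec\imath,j,\vec k)$ with $\vec\imath<j<\vec k$ in $I$. Choose $\xi$ with $i=i(h_\xi)$ above $\vec\imath$. Let $\varrho:L\to L$ be the elementary embedding which fixes $I\cap i$ pointwise and maps $I\setminus i$ onto $I\setminus j$. Its critical point is $i$, so it lifts to an embedding of $L[h^-\restriction i]$ into $L[h^-]$.

The name for $D$ is in the range of $\varrho$. So $D=\varrho(D')$ for some $D'$ which is dense for stage $i$. Some proper initial segment of $g(h_\xi)$ lies in $D'$. It is fixed by $\varrho$, so it lies in $D$.

(b) Build a descending sequence of full conditions along the indiscernibles in $(i(h),j]$. Use (a) at limits. To pass from an indiscernible $i$ to the next one, $i^*$, apply Lemma 10 to the part of $\mathbb E_{i^*+1}$ after stage $i$. Work below the condition which places the current second coordinate at stage $i^*$. ⊣

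Since $\langle W,F\rangle$ has a definable wellorder, Lemma 13 shows that $\mathbb H^*$ is distributive over it. Hence so is $\mathbb H$. Take an $\mathbb H$-generic over $\langle W,F\rangle$, and let $H$ be the filter on $\mathbb E_\kappa$ generated by its union. Property 1 follows from distributivity, Lemma 13(b) and the $\kappa$-chain condition.

For property 2, let $(h_0,s_0)\in\mathbb H^*$, and suppose that $h_0$ forces in $\mathbb H$ that $\langle\dot D_\xi\mid\xi<\delta\rangle$ is a sequence of open dense subclasses of $\mathrm{Coh}(H)$. Here $\delta<\kappa$ and the sequence is given by a fixed definition. The classes
$$D^*_\xi=\{(h,s)\mid h\Vdash s\in\dot D_\xi\}$$
are open and dense in $\mathbb H^*$ below $(h_0,s_0)$. So for each $h\le h_0$ there is $(h',s)\le(h,s_0)$ in all of them. Then $h'$ forces that $s_0$ has an extension in every $\dot D_\xi$. Property 2 follows by genericity, and the countable case of Theorem 1 is proved.

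*Proof of Theorem 1 for $W=V_\kappa$.* Fix $F\subseteq\kappa$ with $V_\kappa=L_\kappa[F]$. Since $0^\#$ exists, $\lambda=(\kappa^+)^L$ has cardinality $\kappa$. Choose a transitive $R\models ZFC^-$ of size $\kappa$ which has $V_\kappa$, $F$ and $L_\lambda$ as elements.

Lemmas 10 and 13 did not use the countability of $W$. So $\mathbb H^*$ has a dense ${<}\kappa$-closed subset, and $V$ contains an $\mathbb H^*$-generic over $R$. Now $\mathbb H^*$ is dense in the iteration of $\mathbb H$ followed by $\mathrm{Coh}(H)$. We therefore obtain $H$, together with a function $g:\kappa\to\kappa$ which is $\mathrm{Coh}(H)$-generic over $R[H]$. Choose $N$ as in the proof of Lemma 8. Then $N\in L_\lambda[H]\subseteq R[H]$.

In a generic extension of $V$ in which $\kappa$ is countable, the whole argument above applies to $W,F,H,N$. There $M$ and $G$ are defined in an absolute way from $W,F,H,Y_\Gamma,P_\Gamma$. So it is enough to find a decisive $\Gamma\subseteq\mathbb S_F$ with $Y_\Gamma,P_\Gamma\in V$. We do this in $V$, representing frames by their codes. The forcing relation of $\mathbb S_F$ is defined by recursion from $\mathfrak A_F$ and $N$, so it belongs to $R[H]$.

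Let $\mathbb T\in N$ be the tree of descending sequences of frames $(\gamma^l,U^l)$, of length less than $\kappa$, which begin with $(0,\Omega_0)$ and are continuous. Continuity means that for limit $l$,
$$\gamma^l=\sup_{\iota<l}\gamma^\iota,\qquad U^l=\{(F',z)\in\Omega_{\gamma^l}\mid (F',z\cap\gamma^\iota)\in U^\iota\text{ for all }\iota<l\}.$$
This tree is ${<}\kappa$-closed in $N$, and the corresponding map $\pi$ from the proof of Lemma 8 belongs to $L_\lambda[H]$. So $g$ yields a branch $\langle(\gamma^l,U^l)\mid l<\kappa\rangle\in V$ which is generic over $R[H]$.

List the sentences of the forcing language in order type $\kappa$. Starting from $(0,\Omega_0,\emptyset)$, choose descending conditions $(\gamma^{l_\xi},U^{l_\xi},z_\xi)$, $\xi<\kappa$, so that the condition with index $\xi+1$ decides the $\xi$-th sentence.

The successor step is possible by density. Indeed, if a node extending the branch past $l_\xi$ ends with $(\gamma',U')$, then $(\gamma',U',z_\xi)$ has an extension deciding the sentence, and the frame of this extension can be appended to the node. At limits we take suprema and unions, which stay in $V_\kappa$ because $\kappa$ is inaccessible. These conditions generate the required $\Gamma$. ⊣

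*Proof of Theorem 2.* Each Silver indiscernible $\kappa$ for $L[0^\#]$ is inaccessible in $L[0^\#]$, and $L_\kappa[0^\#]\models\Phi$. Apply Theorem 1 inside $L[0^\#]$, and let $(M^\kappa,G^\kappa)$ be the least solution for $L_\kappa[0^\#]$.

For indiscernibles $\kappa<\kappa'$ there is an elementary embedding of $L[0^\#]$ into itself with critical point $\kappa$ which sends $\kappa$ to $\kappa'$. Hence the structures $\langle L_\kappa[0^\#],M^\kappa,G^\kappa\rangle$ form an elementary chain. Its union $\langle L[0^\#],M,G\rangle$ is definable from $0^{\#\#}$. The conclusions of Theorem 1 are first-order schemes about these structures, so they hold in the union. ⊣

**References**

[1] A. Beller, R. Jensen and P. Welch, *Coding the Universe*, Cambridge University Press, 1982.

[2] L. Bukovský, Characterization of generic extensions of models of set theory, *Fund. Math.* 83 (1973).

[3] S. D. Friedman, Minimal universes, arXiv:math/9211205.

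[4] S. D. Friedman, The Genericity Conjecture, *J. Symbolic Logic* 59 (1994); arXiv:math/9211203.

[5] S. D. Friedman, *Fine Structure and Class Forcing*, de Gruyter, 2000.

[6] S. D. Friedman, The stable core, *Bull. Symbolic Logic* 18 (2012).

[7] P. Holy, R. Krapf and P. Schlicht, Characterizations of pretameness and the Ord-cc, arXiv:1710.10825.

[8] K. Kunen, Saturated ideals, *J. Symbolic Logic* 43 (1978).

[9] K. McAloon, Consistency results about ordinal definability, *Ann. Math. Logic* 2 (1971).

[10] M. C. Stanley, Invisible genericity and $0^\#$, *J. Symbolic Logic* 63 (1998).

[11] M. C. Stanley, Outer models and genericity, *J. Symbolic Logic* 68 (2003).

[12] J. R. Steel, Forcing with tagged trees, *Ann. Math. Logic* 15 (1978).

[13] D. Taranovsky, posting to the FOM list, quoted by M. Dowd on 24 November 2022, cs.nyu.edu/pipermail/fom/2022-November/023651.html.
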